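\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\Cyl}{\mathcal FC_b^\infty}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\head}[1]{\medskip\noindent\textsc{#1}\quad}

\begin{document}
\title{The $P(\phi)_2$ Hamiltonian as the Dirichlet Operator of its Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $P(\phi)_2$ field in infinite volume is determined by its vacuum measure: the Hilbert space is the $L^2$ space of this measure, and the Hamiltonian is its Dirichlet operator, which is Markov unique. This holds at every coupling, for all translation invariant Gibbs measures with the usual exponential moment bounds. These measures therefore have the global Markov property for half planes, and they are automatically reflection positive and Euclidean invariant.
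\end{abstract}

\tableofcontents

\section{Background and Introduction}

One of the oldest motives for non-Gaussian analysis in infinite dimensions comes from quantum field theory. Coester and Haag \cite{CH60} and Araki \cite{Ar60} proposed that a canonical field theory is encoded in one probability measure $\nu$, the law of the time zero field in the vacuum. The Hilbert space should be $L^2(\nu)$, and the Hamiltonian should be the operator of the energy form $\frac12\int|\nabla F|^2\,d\nu$. For accounts of this program see \cite{AHS77,BK95,HKPS93}.

\medskip
A calculus of test and generalized functions for non-Gaussian measures was built in \cite{ADKS96} under a smoothness condition on the logarithmic derivative. Kondratiev, Streit, Westerkamp and Yan \cite{KSWY98} removed that condition. Their calculus applies to the vacua of the $P(\phi)_2$ models, but whether analysis on $L^2(\nu)$ recovers the field theory is a separate question. Albeverio and H\o egh-Krohn \cite{AH77} constructed the energy form at weak coupling and showed that it agrees with the form of the Hamiltonian on cylinder functions, see also \cite{AHPRS90}. Two steps remained.

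\medskip
First, the time zero field has to generate the Hilbert space. This is Nelson's Markov property \cite{Ne73} for a half plane. It was proved for weak trigonometric interactions \cite{AH79}, exponential interactions \cite{Ze84} and weakly coupled $\phi^4_2$ \cite{AHZ89}. For general Gibbs measures it can fail \cite{Is86}. Second, the cylinder functions have to be a form core for the Hamiltonian. This is known with a space cutoff, see \cite{RZ92,Eb99}. The general uniqueness criteria \cite{AKR95,Eb99} require quantitative control of the logarithmic derivative of $\nu$, for which no formula is available. To our knowledge the second step has been open in infinite volume for every non-quadratic $P$, even at weak coupling.

\bigskip\noindent
\textit{Aim of this paper.} We carry out both steps for every translation invariant $P(\phi)_2$ Gibbs measure whose Wick powers obey the standard exponential bounds. We use no small coupling, mass gap, correlation inequality or uniqueness of the Gibbs measure. Critical points and coexisting phases are thus included.

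\bigskip\noindent
\textit{Main results.} Let $\mu$ be such a measure and $\nu$ its time zero marginal. Then
\begin{itemize}
\item $\mu$ is the law of the stationary diffusion associated with the closure of the energy form of $\nu$ (Theorem \ref{main});
\item the Dirichlet operator of $\nu$ on cylinder functions is $L^1$-unique, hence Markov unique (Theorem \ref{main});
\item $\mu$ is reflection positive, its Hilbert space is $L^2(\nu)$, and its Hamiltonian is the Dirichlet operator, with the polynomials as a form core (Corollaries \ref{OS} and \ref{poly});
\item $\mu$ is Markov across every straight line and is invariant under the full Euclidean group (Corollary \ref{euclid}).
\end{itemize}

The proof rests on an area law (Theorem \ref{area}). Take finitely many modes of the field which fill an interval, and replace them by an independent reversible diffusion with the same one-time law. This lowers the entropy by at least half the mean square difference of the two drifts. It changes the potential energy only near the ends of the interval. Since a Gibbs measure minimizes free energy, the difference of the drifts stays bounded as the interval grows. Translation invariance then makes each of its components tend to zero.

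Several of these ideas have precedents. Comparison with a product of marginals gives the area law for mutual information in \cite{WVHC08}. Entropy was related to the global Markov property of lattice systems in \cite{GKS90}, and to drifts of infinite dimensional diffusions in \cite{FW86}. That a bounded approximation error can suffice for uniqueness is an idea of Eberle \cite[Chapter 5]{Eb99}.

\section{Preliminaries}

We write $(\cdot,\cdot)$ and $|\cdot|$ for the inner product and norm of $L^2(\R)$ or $L^2(\R^2)$, and $\|\cdot\|_p$ for the norm of $L^p$ with Lebesgue measure. The letter $c$ denotes constants which may change from line to line.

\subsection{Some facts on finite dimensional diffusions}

Let $K$ be a finite dimensional Euclidean space. We need F\"ollmer's entropy formula \cite{Fo86} and the regularity theorem of Bogachev and R\"ockner \cite{BR95}.

\begin{theorem}\label{follmer}
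Let $(X_t)_{0\le t\le T}$ be a continuous $K$-valued process, let $\cG_0\supset\sigma(X_0)$ be a $\sigma$-field, and put $\cG_t=\cG_0\vee\sigma(X_u:u\le t)$. Let $\mathrm{Ent}_T$ be the expected relative entropy of the conditional law of $X$ given $\cG_0$ with respect to Wiener measure started at $X_0$. If $\mathrm{Ent}_T<\infty$, there is an adapted process $\tilde b$ such that $X_t-X_0-\int_0^t\tilde b_u\,du$ is a $(\cG_t)$-Brownian motion and
$\frac12\E\int_0^T|\tilde b_t|^2dt=\mathrm{Ent}_T$.
\end{theorem}

\begin{theorem}\label{BR}
Let $\sigma$ be a probability measure on $K$ and $B\in L^2(\sigma;K)$. Suppose that $\int(\frac12\Delta F+B\cdot\nabla F)\,d\sigma=0$ for all $F\in C_c^\infty(K)$. Then $\sigma$ has a density $\psi^2$ with $0\le\psi\in H^1(K)$, and $\nabla\psi/\psi$ is the orthogonal projection of $B$ onto the closure of $\{\nabla F:F\in C_c^\infty(K)\}$ in $L^2(\sigma;K)$.
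\end{theorem}

\subsection{Local cosine bases}\label{basis}

We shall use a basis of $L^2(\R)$ whose elements become slowly \emph{wider} as their frequency grows. Fix $m>0$ and put $\omega(p)=(p^2+m^2)^{1/2}$. Even functions of $p$ are identified with Fourier multipliers. For a parameter $0<\epsilon\le\frac14$ and $i\in\mathbb Z$ let
\[
p_i=\operatorname{sgn}(i)\,|i|^{1/(1+\epsilon)},\qquad d_i=p_{i+1}-p_i,\qquad \omega_i=\omega(p_i).
\]
Then
\begin{equation}\label{sum}
d_i\le1,\qquad d_i\asymp\omega_i^{-\epsilon},\qquad \sum_i d_i\,\omega_i^{-1-\delta}<\infty\quad\text{for all }\delta>0 .
\end{equation}
For $\lambda=(i,j)\in\mathbb Z\times\mathbb N_0$ put $x_\lambda=\pi(j+\frac12)/d_i$. By the theorem of Coifman and Meyer \cite{CM91} there are smooth real windows $\chi_i$, supported in $[p_i-\frac12d_{i-1},\,p_{i+1}+\frac12d_{i+1}]$ and with $|\chi_i^{(l)}|\le c_l\,d_i^{-l}$, such that the functions
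\[
u_\lambda(p)=(2/d_i)^{1/2}\,\chi_i(p)\cos\big(x_\lambda(p-p_i)\big)
\]
form an orthonormal basis of $L^2(\R)$. The Hartley transform is orthogonal and diagonalizes even multipliers. Hence
\[
e_\lambda(x)=(2\pi)^{-1/2}\int u_\lambda(p)(\cos px+\sin px)\,dp
\]
is a real orthonormal basis contained in $\cS(\R)$. Since $d_i\to0$, the spaces
\[
K_L=\operatorname{span}\{e_\lambda:x_\lambda\le L\}
\]
are finite dimensional. Let $\partial_iL$ be the set of pairs $\lambda=(i,j)$, $\lambda'=(i',j')$ with $|i-i'|\le1$ and $x_\lambda\le L<x_{\lambda'}$. Matrix elements of even multipliers vanish when $|i-i'|>1$.

\begin{lemma}\label{B}
The following holds with constants independent of $\lambda=(i,j)$ and $L$.

\noindent{\rm (B1)} If $q$ is even and $|q^{(l)}|\le M d_i^{-l}$ on $\operatorname{supp}\chi_i$ for $0\le l\le3$, then
\[
|(qe_\lambda)(x)|\le cM\,d_i^{1/2}\big(1+d_i\big||x|-x_\lambda\big|\big)^{-3}.
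\]
{\rm (B2)} \ $\displaystyle\sum_{\partial_iL}|(\omega^2e_\lambda,e_{\lambda'})|\le c\,d_i\omega_i$ \ and \ $\displaystyle\sum_{\partial_iL}|(\omega^{-1}e_\lambda,e_{\lambda'})|\le c\,d_i\omega_i^{-2}$.

\noindent{\rm (B3)} The expansion of any $\xi\in\cS(\R)$ in this basis converges in $\cS(\R)$.
\end{lemma}

\begin{proof}
The function $qe_\lambda$ is a combination, with bounded coefficients, of the four integrals $d_i^{-1/2}\int q\chi_i\,e^{\mathrm ip(\pm x\pm x_\lambda)}dp$. Three integrations by parts give (B1). In the same way
\[
|(qe_\lambda,e_{\lambda'})|\le cM(1+d_i|x_\lambda-x_{\lambda'}|)^{-3}.
\]
In $\partial_iL$ the numbers $d_ix_\lambda$ and $d_ix_{\lambda'}$ run through progressions with steps of order one, on opposite sides of $d_iL$. So these bounds sum to at most $cM$. As $\lambda\ne\lambda'$, we may replace $q$ by $q-q(p_i)$. This allows $M=c\,d_i\omega_i$ for $q=\omega^2$ and $M=c\,d_i\omega_i^{-2}$ for $q=\omega^{-1}$, which proves (B2). Finally, integration by parts shows that $(\xi,e_\lambda)$ decays faster than any power of $|i|+j$, while each Schwartz seminorm of $e_\lambda$ grows at most polynomially.
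\end{proof}

\section{Euclidean measures}

Points of $\R^2$ are written $y=(t,x)$. Let $A=-\Delta+m^2$ and $C=A^{-1}$, and let $\mu_0$ be the centered Gaussian measure on $\cS'(\R^2)$ with covariance $C$. Wick monomials always refer to $\mu_0$:
\[
\sum_n\frac{z^n}{n!}\,\wick{\phi(f)^n}=\exp\Big(z\phi(f)-\frac{z^2}2(f,Cf)\Big).
\]
Let $\delta^\kappa_y$ be a smooth, nonnegative, radial mollifier with center $y$ and radius $1/\kappa$. Fix a real polynomial $P$ which is bounded below, and put $N=\max(2,\deg P)$. We make two assumptions on a probability measure $\mu$ on $\cS'(\R^2)$, whose expectation is denoted by $\E$.

\head{Assumption 1} For $1\le n<N$ and $g\in C_c^\infty(\R^2)$ the limit
\[
\wick{\phi^n}(g)=\lim_{\kappa\to\infty}\int g(y)\,\wick{\phi(\delta_y^\kappa)^n}\,dy
\]
exists in $\mu$-probability. There are $1\le r<\infty$ and $\varepsilon_0>0$ such that $\E\exp|\wick{\phi^n}(g)|\le2$ whenever $\|g\|_1+\|g\|_r\le\varepsilon_0$.

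\medskip
This is an analyticity condition of the type used in \cite{KSWY98}, imposed on the Wick powers. These extend by continuity to $g\in L^1\cap L^r$, with the same bound. We put $\wick{\phi^0}(g)=\int g$ and
\[
s=Nr,\qquad V_h=\sum_{j=1}^N\frac1{j!}\,\wick{P^{(j)}(\phi)}(h^j),\qquad h\in L^1\cap L^s .
\]
Thus $V_h$ is the change of $\int\wick{P(\phi)}\,dy$ under $\phi\mapsto\phi+h$.

\head{Assumption 2} For $h\in C_c^\infty(\R^2)$ and measurable $F\ge0$,
\begin{equation}\label{RN}
\E F(\phi-h)=\E\big[F(\phi)\rho(h,\phi)\big],\qquad
\rho(h,\phi)=e^{-\phi(Ah)-\frac12(h,Ah)-V_h}.
\end{equation}

\begin{definition}
A \emph{state} is a translation invariant probability measure on $\cS'(\R^2)$ which satisfies Assumptions 1 and 2.
\end{definition}

\head{Note.} Reflection invariance, reflection positivity and rotation invariance are not assumed.

\head{Example.} A Gibbs measure in the sense of \cite{GRS75} is locally absolutely continuous with respect to $\mu_0$. Its conditional law in a bounded region $\Lambda$, given the exterior, is that of $\mu_0$ multiplied by $\exp(-\int_\Lambda\wick{P(\phi)})$ and normalized. So its Wick powers exist, and the Cameron--Martin formula gives Assumption 2. Assumption 1, with $r=N$, follows from the standard bounds
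\[
\E\exp\big(\wick{\phi^n}(g)\big)\le\exp\big(c\|g\|_1+c\|g\|_p^p\big),\qquad p=N/(N-n).
\]
For the infinite volume measures with $P$ even plus linear, which include $\phi^4_2$ at every coupling and external field, see \cite{GRS75} and \cite[Chapters 11 and 12]{GJ87}. For the construction of infinite volume measures with general $P$ see \cite{FS77}.

\medskip
From now on $\mu$ is a state. No further input from constructive field theory is used.

\subsection{Appell kernels with respect to the free field}

Let $\mathcal B$ be the Banach space of distributions $f$ with
\[
\|f\|_*=\|Cf\|_1+\|Cf\|_s<\infty ,
\]
and let $\mathcal B_1$ consist of those $f\in\mathcal B$ with $(f,Cf)<\infty$. The kernel of $C$ lies in $L^1\cap L^s$. Hence $\delta_y\in\mathcal B$, its norm does not depend on $y$, and $\delta^\kappa_y\to\delta_y$ in $\mathcal B$.

\begin{lemma}\label{kernels}
There are symmetric $n$-linear forms $w_n$ on $\mathcal B$ with $w_0=1$ and
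\begin{equation}\label{wn}
|w_n(f_1,\dots,f_n)|\le n!\,c^n\|f_1\|_*\cdots\|f_n\|_*
\end{equation}
such that the following holds with $W(f)=\sum_nw_n(f,\dots,f)/n!$. The field extends to $\mathcal B_1$, and for real $f\in\mathcal B_1$, $p\ge1$ and small $z$,
\begin{gather}
\|\phi(f)\|_{L^p(\mu)}\le c\,p\,\big(\|f\|_*+(f,Cf)^{1/2}\big),\label{mom}\\
\E\, e^{z\phi(f)}=e^{z^2(f,Cf)/2}\,W(zf).\label{lap}
\end{gather}
Moreover \eqref{RN} holds for all $h\in H^1\cap L^1\cap L^s$.
\end{lemma}

\head{Remark.} In the language of \cite[Sections 7 and 10]{KSWY98}, $W$ is the $S_{\mu_0}$-transform of the positive distribution $d\mu/d\mu_0$.

\begin{proof}
Put $W(f)=\E\exp(-V_{Cf})$. By Assumption 1 the exponential series converges uniformly on a small ball in the complexification of $\mathcal B$. So $W$ is bounded and holomorphic there. Cauchy's inequality and polarization give \eqref{wn}.

Let $f=Ah$ with $h\in C_c^\infty$. Formula \eqref{RN} for the shift $zh$ and $F=e^{z\phi(f)}$ gives \eqref{lap}. Comparing coefficients gives \eqref{mom}. Such $f$ are dense in $\cS(\R^2)$ and in $\mathcal B_1$, so both formulas extend.

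Finally let $h_n\in C_c^\infty$ tend to $h$ in $H^1\cap L^1\cap L^s$. Then $\rho(h_n,\cdot)\to\rho(h,\cdot)$ in probability. The numbers
\[
\E\big[\rho(h_n,\phi)\log\rho(h_n,\phi)\big]=\E\log\rho(h_n,\phi-h_n)=-\E\log\rho(-h_n,\phi)
\]
are bounded. So the convergence holds in $L^1(\mu)$. We pass to the limit in \eqref{RN} for bounded continuous cylinder functions $F$, which suffices.
\end{proof}

\subsection{Sharp time fields}

For $\xi\in\cS(\R)$ we have
\begin{equation}\label{sharp}
\big(C(\delta_t\otimes\xi)\big)(u,\cdot)=(2\omega)^{-1}e^{-|u-t|\omega}\xi .
\end{equation}
The operator $e^{-u\omega}$ has a positive kernel of mass $e^{-um}$. Hence $\delta_t\otimes\xi\in\mathcal B_1$, and we define $\phi_t(\xi)=\phi(\delta_t\otimes\xi)$. For $f=(\delta_t-\delta_u)\otimes\xi$, both $\|f\|_*$ and $(f,Cf)$ are $O(|t-u|)$. By \eqref{mom} and Kolmogorov's criterion, $t\mapsto\phi_t(\xi)$ has a continuous version. By nuclearity each $\phi_t$ can be realized as a random element of $\cS'(\R)$.

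The law $\nu$ of $\phi_0$ is the \emph{vacuum measure}. Let $\cF_t$ be the completion of $\sigma(\phi_u:u\le t)$. Time translations act on $L^2(\mu)$ by a strongly continuous unitary group $\theta_t$, with $\theta_t\phi_0(\xi)=\phi_t(\xi)$.

\begin{lemma}\label{wickt}
For all $n\ge0$ and $\xi\in\cS(\R)$ the limit
\[
\wick{\phi_t^n}(\xi)=\lim_{\kappa\to\infty}\int\xi(x)\,\wick{\phi(\delta^\kappa_{(t,x)})^n}\,dx
\]
exists in $L^2(\mu)$. The limit and its approximants have norm at most $c_n(\|\xi\|_1+\|\xi\|_2)$. For $n<N$ and $\eta\in C_c(\R)$,
\begin{equation}\label{fubini}
\wick{\phi^n}(\eta\otimes\xi)=\int\eta(t)\,\wick{\phi_t^n}(\xi)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{lap},
\[
\E\big[\wick{\phi(f)^n}\,\wick{\phi(f')^n}\big]=\sum_{j=0}^nj!\binom nj^2(f,Cf')^j\,w_{2n-2j}(f,\dots,f,f',\dots,f').
\]
Take $f=\delta^\kappa_{(t,x)}$ and $f'=\delta^{\kappa'}_{(t,x')}$. The last factor is bounded and converges as $\kappa,\kappa'\to\infty$. The covariance $(f,Cf')$ converges for $x\ne x'$ and is at most $c(1+\log^+|x-x'|^{-1})$. This gives the norm bound, and dominated convergence gives the Cauchy property. By stationarity the convergence is uniform in $t$. So \eqref{fubini} holds for $\eta,\xi\in C_c^\infty$, and then in general by continuity.
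\end{proof}

In particular $\cF_0$ is the $\sigma$-field generated by the field in the half plane $t<0$.

\section{Finitely many modes}

Let $K\subset\cS(\R)$ be a finite dimensional subspace, with the inner product of $L^2(\R)$. Define the continuous $K$-valued process $X$ by $(X_t,\xi)=\phi_t(\xi)$ for $\xi\in K$. Adding $g\in K$ to $\phi_t$ changes the potential energy by
\begin{equation}\label{J}
J_t(g)=\phi_t(\omega^2g)+\frac12|\omega g|^2+\sum_{j=1}^N\frac1{j!}\,\wick{P^{(j)}(\phi_t)}(g^j).
\end{equation}
We regard $J_t$ as a random polynomial on $K$. Its coefficients are stationary processes in $L^2(\mu)$, of which we take jointly measurable versions. So $J_t$ can be evaluated at random points. Put
\[
U_t(g)=J_t(g-X_t)-J_t(-X_t),\qquad\text{so that}\qquad J_t(g)=U_t(X_t+g)-U_t(X_t).
\]
The coefficients of $U_t$ lie in $L^p(\mu)$ for $p<2$, because $X_t$ has all moments.

\subsection{Conditional laws}

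Call $h$ \emph{admissible} if $t\mapsto h_t=h(t,\cdot)$ is a continuous, piecewise linear, compactly supported $K$-valued function. By Lemma \ref{kernels} and \eqref{fubini}, formula \eqref{RN} holds for such $h$ with
\begin{equation}\label{RNK}
\rho(h,\phi)=\exp\Big(-\int\dot h_t\cdot dX_t-\frac12\int|\dot h_t|^2dt-\int J_t(h_t)\,dt\Big).
\end{equation}
The first integral is a finite sum of increments.

Since $\mu$ is quasi-invariant under $\phi\mapsto\phi+h$, we may apply this shift to the approximants in Lemma \ref{wickt} and pass to the limit. It turns $\wick{\phi_t^n}(\xi)$ into $\sum_j\binom nj\wick{\phi_t^j}(\xi h_t^{n-j})$. Hence it turns $X_t$ into $X_t+h_t$, and $J_t(g)$ into $J_t(g+h_t)-J_t(h_t)$. The polynomial $U_t$ is therefore unchanged.

\begin{lemma}\label{bridge}
Let $t_0<t_1$. Let $\cI$ be the $\sigma$-field of events which are invariant, up to null sets, under the admissible shifts supported in $[t_0,t_1]$. Put $\cU(\gamma)=\int_{t_0}^{t_1}U_t(\gamma_t)\,dt$. Given $\cI$, the law of $X$ on $[t_0,t_1]$ is proportional to $e^{-\cU}$ times the law of the Brownian bridge from $X_{t_0}$ to $X_{t_1}$.
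\end{lemma}

\begin{proof}
The end points and the functional $\cU$ are $\cI$-measurable. Let $\sigma$ be a regular conditional law of the path, and put $\sigma'=e^{\cU}\sigma$. Almost surely $\cU$ is bounded on balls of the supremum norm, so $\sigma'$ is finite on such balls.

Subtract from a path $\gamma$ the linear interpolation of its end points, and expand the rest $\gamma^\circ$ in the Schauder basis $(h_k)$. Here the $\dot h_k$ are the orthonormal $K$-valued Haar functions, and the coefficients are $\zeta_k=\int\dot h_k\cdot d\gamma$. By \eqref{RNK}, almost surely
\[
\int F(\gamma-h)\,d\sigma'=\int F(\gamma)\,e^{-\int\dot h\cdot d\gamma-\frac12\int|\dot h|^2}d\sigma'
\]
for all $F\ge0$ and all rational combinations $h$ of the $h_k$. Thus $\exp(\frac12\sum_{k\le n}\zeta_k^2)\,\sigma'$ is invariant under rational translations of $(\zeta_1,\dots,\zeta_n)$. It follows that $\sigma'$ is the product of the standard Gaussian law of these coefficients and some measure for the remainder $\gamma^\circ-S_n$, where $S_n=\sum_{k\le n}\zeta_kh_k$.

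Let $n$ run through complete dyadic generations. Then $S_n$ interpolates $\gamma^\circ$ linearly. So the Gaussian probability of $\|S_n\|_\infty\le1$ is at least the probability $c_0>0$ that the Brownian bridge stays in the unit ball. Hence
\[
c_0\,\sigma'\big(\|\gamma^\circ-S_n\|_\infty\le1\big)\le\sigma'\big(\|\gamma^\circ\|_\infty\le2\big)<\infty .
\]
Since $S_n\to\gamma^\circ$ uniformly, Fatou's lemma shows that $\sigma'$ is finite. After normalization the $\zeta_k$ are independent standard Gaussian variables, as claimed.
\end{proof}

\subsection{The variational inequality for the drift}

For $0\le\psi\in H^1(K)$ with $\int\psi^2=1$ and $\int|g|^N\psi^2\,dg<\infty$ put
\[
\Theta_K(\psi)=\frac12\int_K|\nabla\psi|^2dg+\int_K\E\big[J_0(g-X_0)\big]\,\psi(g)^2dg .
\]

\begin{proposition}\label{drift}
There is a continuous linear map $b:\cS(\R)\to L^2(\mu)$, commuting with space translations, with the following property. For any $K$ define $b_K\in L^2(\mu;K)$ by $(b_K,\xi)=b(\xi)$, $\xi\in K$. Then
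\begin{equation}\label{sde}
X_t-X_0-\int_0^t\theta_ub_K\,du,\qquad t\ge0,
\end{equation}
is an $(\cF_t)$-Brownian motion, and $\frac12\E|b_K|^2\le\Theta_K(\psi)$ for every $\psi$ as above.
\end{proposition}

\begin{proof}
Fix $K$. The expectation in $\Theta_K$ is a polynomial in $g$ of degree at most $N$. By approximation we may therefore assume that $\psi$ is smooth, positive, and equal to a Gaussian function outside a compact set.

\textit{Step 1: the entropy.} Let $G_t$ be the heat kernel of $\frac12\Delta$ on $K$. Put
\[
Z_{t_0,t_1}(g,g')=G_{t_1-t_0}(g-g')\;\E^{\rm br}e^{-\cU}\in(0,\infty],
\]
where $\E^{\rm br}$ integrates over the bridge from $g$ to $g'$ on $[t_0,t_1]$. By Lemma \ref{bridge}, for the end points $X_{t_0},X_{t_1}$ we have $\E^{\rm br}e^{-\cU}=1/\E[e^{\cU(X)}|\cI]$. As $G_1\le1$, Jensen's inequality gives, on intervals of length one,
\begin{align}
\log Z_{t,t+1}(X_t,X_{t+1})&\le-\E[\,\cU(X)\mid\cI\,],\label{Zup}\\
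\log Z_{t,t+1}(g,g')&\ge\log G_1(g-g')-\E^{\rm br}\,\cU .\label{Zlow}
\end{align}

Let $\cG_0$ be generated by $\cF_0$ and all $\phi_t(\xi)$ with $t\in\R$ and $\xi\perp K$. The filtration $(\cG_t)$ of Theorem \ref{follmer} then contains $(\cF_t)$. Let $T>1$, and let $\cI$ belong to the interval $[0,T+1]$, so that $\cG_0\subset\cI$. Given $\cI$, the law of $X$ on $[0,T]$ has the density
\[
\exp\Big(-\int_0^TU_t(\gamma_t)\,dt\Big)\,\frac{Z_{T,T+1}(\gamma_T,X_{T+1})}{Z_{0,T+1}(X_0,X_{T+1})}
\]
with respect to Wiener measure started at $X_0$. Convexity of the entropy, stationarity and \eqref{Zup} yield
\begin{equation}\label{ent}
\mathrm{Ent}_T\le-(T+1)\,\E U_0(X_0)-\E\log Z_{0,T+1}(X_0,X_{T+1}).
\end{equation}

\textit{Step 2: the trial process.} Let $Y$ be the stationary diffusion with generator $\frac12\Delta+\nabla\log\psi\cdot\nabla$, independent of $\phi$. Its one-time density is $\psi^2$. Now $Z_{0,T+1}(g,g')$ is the integral of
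\[
Z_{0,1}(g,\gamma_1)\,e^{-\int_1^TU_t(\gamma_t)dt}\,Z_{T,T+1}(\gamma_T,g')
\]
over Brownian paths on $[1,T]$ whose starting point is distributed by Lebesgue measure. The law of $Y$ has a density with respect to this path measure. By Girsanov's formula, the logarithm of that density has expectation $\int\psi^2\log\psi^2+\frac{T-1}2\int|\nabla\psi|^2$ under the law of $Y$.

We change to the law of $Y$, apply Jensen's inequality, insert $g=X_0$ and $g'=X_{T+1}$, and take the expectation. By \eqref{Zlow} and stationarity, the two boundary factors contribute at least a constant independent of $T$. Hence
\[
\E\log Z_{0,T+1}(X_0,X_{T+1})\ge-(T-1)\Big(\frac12\int|\nabla\psi|^2+\int\E[U_0(g)]\,\psi^2dg\Big)-c .
\]
Since $U_0(g)-U_0(X_0)=J_0(g-X_0)$, we obtain from \eqref{ent}
\[
\mathrm{Ent}_T\le T\,\Theta_K(\psi)+c,
\]
where $c$ depends on $K$ and $\psi$ but not on $T$.

\textit{Step 3: the drift.} Theorem \ref{follmer} provides a $(\cG_t)$-drift $\tilde b$. Put $I_t=\int_0^t\E[\tilde b_u|\cF_u]\,du$. Then $X_t-X_0-I_t$ is a continuous $(\cF_t)$-martingale with the quadratic variation of Brownian motion, so it is a Brownian motion. Moreover
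\[
\frac12\,\E\int_0^T|\dot I_t|^2dt\le T\,\Theta_K(\psi)+c.
\]
Uniqueness of the semimartingale decomposition shows that $I$ does not depend on $T$, and that $I_{t+u}-I_t=\theta_tI_u$. The curve $t\mapsto I_t$ in $L^2(\mu;K)$ is differentiable almost everywhere. By the last identity it has a right derivative $b_K$ at $0$, and $\dot I_t=\theta_tb_K$. Dividing by $T$ and letting $T\to\infty$ gives the asserted inequality.

The same uniqueness shows that $b(\xi)=(b_K,\xi)$ does not depend on the choice of $K\ni\xi$, is linear, and commutes with space translations. Finally take $K=\R\xi$ with $|\xi|=1$, and a fixed $\psi$. By \eqref{mom} and Lemma \ref{wickt}, $\Theta_K(\psi)$ is bounded by a polynomial in one Schwartz seminorm of $\xi$. So $b$ is bounded on a nonempty open set, and hence continuous.
\end{proof}

Let $X'$ be an independent copy of $X_0$. We call
\[
\Gamma(K)=\E\,J_0(X'-X_0)
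\]
the \emph{cost of resampling} the modes in $K$.

\begin{corollary}\label{defect}
The law of $X_0$ has a density $\psi_K^2$ with $\psi_K\in H^1(K)$. The vector $\bar b_K=(\nabla\psi_K/\psi_K)(X_0)$ satisfies
\[
\E|b_K-\bar b_K|^2\le2\,\Gamma(K).
\]
\end{corollary}

\begin{proof}
By It\^o's formula and stationarity, Theorem \ref{BR} applies with $B(X_0)=\E[b_K|X_0]$. It gives the density, and also
\[
\E|b_K-\bar b_K|^2=\E|b_K|^2-\int|\nabla\psi_K|^2 .
\]
Now take $\psi=\psi_K$ in Proposition \ref{drift}.
\end{proof}

\section{The area law}

We use the basis of Section \ref{basis} with $\epsilon=1/(2s)$. A distribution $\xi$ on $\R$ is identified with $\delta_0\otimes\xi$, which gives a meaning to $C\xi$ and $\|\xi\|_*$. For $x\in\R$ split the point mass at $x$ as
\[
\delta_x=\delta_x^{\rm in}+\delta_x^{\rm out},\qquad
\delta_x^{\rm in}=\sum_{x_\lambda\le L}e_\lambda(x)e_\lambda,\qquad
\delta_x^{\rm out}=\sum_{x_\lambda>L}e_\lambda(x)e_\lambda .
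\]
The last series converges in $\cS'(\R)$ by (B3). All constants $c$ in this section are independent of $L$.

\begin{lemma}\label{norms}
We have $\|e_\lambda\|_*\le c\,\omega_i^{-1-2\epsilon}$ and
\[
\min\big(\|\delta_x^{\rm in}\|_*,\|\delta_x^{\rm out}\|_*\big)\le c\,\big(1+\big||x|-L\big|\big)^{-2}.
\]
\end{lemma}

\begin{proof}
We apply (B1) to the multiplier $(2\omega)^{-1}e^{-|t|\omega}$ of \eqref{sharp}, with $M=c\,\omega_i^{-1}e^{-c'|t|\omega_i}$ for some $c'>0$. Integration over $(t,x)$ gives
\begin{equation}\label{Cp}
\|Ce_\lambda\|_p\le c\,\omega_i^{-1-1/p}\,d_i^{1/2-1/p},\qquad p=1,s .
\end{equation}
Since $s\ge2$ and $\epsilon\le\frac14$, the first claim follows.

Put $\ell=||x|-L|$. Let $\xi=\sum_\lambda\xi_\lambda e_\lambda$ be $\delta_x^{\rm in}$ if $|x|>L$, and $\delta_x^{\rm out}$ otherwise. Only indices with $||x|-x_\lambda|\ge\ell$ occur. So (B1) gives
\[
\sum_j|\xi_{(i,j)}|\le c\,d_i^{1/2}(1+d_i\ell)^{-2}\le c\,d_i^{-3/2}(1+\ell)^{-2}.
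\]
With \eqref{Cp} we get
\[
\|C\xi\|_1\le c\,(1+\ell)^{-2}\sum_id_i\,\omega_i^{-2+3\epsilon}.
\]
For the $L^s$ norm we use the Sobolev embedding $H^{1-2/s}(\R^2)\subset L^s(\R^2)$. Integrating out the time frequency gives $\|C\xi\|_s\le c\,|\omega^{-1/2-4\epsilon}\xi|$. At each frequency at most two windows are nonzero, so
\[
\|C\xi\|_s^2\le c\sum_i\omega_i^{-1-8\epsilon}\sum_j\xi_{(i,j)}^2\le c\,(1+\ell)^{-4}\sum_id_i\,\omega_i^{-1-4\epsilon}.
\]
Both sums are finite by \eqref{sum}.
\end{proof}

\begin{theorem}[Area law]\label{area}
We have $\sup_L\Gamma(K_L)<\infty$. Consequently
\[
\sup_L\E|b_{K_L}-\bar b_{K_L}|^2<\infty .
\]
\end{theorem}

\begin{proof}
Let $\phi'$ be an independent copy of $\phi$, and let $X'$ be formed from $\phi'_0$. The function $g=X'-X_0$ is then
\[
g(x)=\phi_0'(\delta_x^{\rm in})-\phi_0(\delta_x^{\rm in}).
\]
We estimate the expectations of the two parts of \eqref{J}.

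\textit{The quadratic part.} Let $\operatorname{Cov}$ be the covariance form of $\nu$. We have
\begin{align*}
\E\,\phi_0(\omega^2g)&=-\sum_{x_\lambda\le L}\operatorname{Cov}(e_\lambda,\omega^2e_\lambda),\\
\tfrac12\,\E|\omega g|^2&=\sum_{x_\lambda,x_{\lambda'}\le L}(\omega^2e_\lambda,e_{\lambda'})\operatorname{Cov}(e_\lambda,e_{\lambda'}).
\end{align*}
Expand $\omega^2e_\lambda$ by (B3). In the sum of the two lines only pairs across the cut survive, and we are left with
\[
-\sum_i\sum_{\partial_iL}(\omega^2e_\lambda,e_{\lambda'})\operatorname{Cov}(e_\lambda,e_{\lambda'}).
\]
By \eqref{lap}, $\operatorname{Cov}(\xi,\xi')=\frac12(\omega^{-1}\xi,\xi')+w_2(\xi,\xi')-w_1(\xi)w_1(\xi')$. So (B2) and Lemma \ref{norms} give, on $\partial_iL$,
\[
|\operatorname{Cov}(e_\lambda,e_{\lambda'})|\le c\big(d_i\omega_i^{-2}+\omega_i^{-2-4\epsilon}\big)\le c\,\omega_i^{-2-\epsilon}.
\]By (B2) again, the quadratic part is bounded by $c\sum_id_i\omega_i^{-1-\epsilon}<\infty$.

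\textit{The interaction.} By linearity it suffices to treat a monomial of degree $n\le N$. Write $[\,\cdot\,]_n$ for the $n$-th derivative in $z$ at $z=0$, and $f=\delta^\kappa_{(0,x)}$. By Lemma \ref{wickt}, the quantity to be bounded is the limit as $\kappa\to\infty$ of
\[
\int\E\Big[e^{z\phi(f)-z^2(f,Cf)/2}\big(e^{zg(x)}-1\big)\Big]_ndx .
\]
By independence and \eqref{lap}, the integrand equals
\[
\Big[e^{-z^2(\delta_x^{\rm in},\,C(f-\delta_x^{\rm in}))}\,W\big(z(f-\delta_x^{\rm in})\big)\,W(z\delta_x^{\rm in})-W(zf)\Big]_n .
\]
For fixed $L$ this is dominated, uniformly in $\kappa$, by a multiple of $\sum_{x_\lambda\le L}|e_\lambda(x)|$. The limit is therefore $\int\Phi(x)\,dx$, where
\begin{align*}
\Phi(x)&=\Big[e^{-z^2\tau(x)}\,W(z\delta_x^{\rm out})\,W(z\delta_x^{\rm in})-W(z\delta_x)\Big]_n,\\
\tau(x)&=\frac12\sum_i\sum_{\partial_iL}(\omega^{-1}e_\lambda,e_{\lambda'})\,e_\lambda(x)e_{\lambda'}(x).
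\end{align*}
The products $e_\lambda e_{\lambda'}$ are uniformly bounded in $L^1\cap L^\infty$. So (B2) and \eqref{sum} give $\|\tau\|_1+\|\tau\|_\infty\le c$. By Lemma \ref{norms}, $\delta_x^{\rm in}$ and $\delta_x^{\rm out}$ are bounded in $\mathcal B$, since their sum is.

By \eqref{wn}, $\Phi$ is a continuous polynomial in $(\tau,\delta^{\rm in},\delta^{\rm out})\in\R\times\mathcal B\times\mathcal B$. It vanishes when $\tau=0$ and one of $\delta^{\rm in},\delta^{\rm out}$ is zero. Hence
\[
|\Phi(x)|\le c\,|\tau(x)|+c\min\big(\|\delta_x^{\rm in}\|_*,\|\delta_x^{\rm out}\|_*\big),
\]
and Lemma \ref{norms} gives $\int|\Phi|\,dx\le c$. The last assertion follows from Corollary \ref{defect}.
\end{proof}

\head{Remark.} Functions of unit width in place of the $e_\lambda$ would give the logarithmically divergent sum $\sum\omega_i^{-1}$ in the quadratic part. This is why the width has to grow with the frequency.

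\section{The logarithmic derivative of the vacuum}

Let $\Cyl$ be the space of functions $F=f(\langle\cdot,\xi_1\rangle,\dots,\langle\cdot,\xi_k\rangle)$ on $\cS'(\R)$ with $\xi_j\in\cS(\R)$ and $f\in C_b^\infty(\R^k)$. Their gradient in $L^2(\R)$ is $\nabla F=\sum_j(\partial_jf)\,\xi_j$. We identify $L^2(\nu)$ with a subspace of $L^2(\mu)$ through $F\mapsto F(\phi_0)$. For integers $n$ we abbreviate $b_n=b_{K_n}$ and $\bar b_n=\bar b_{K_n}$. A function on $K_n$ is regarded as a cylinder function, said to be based on $K_n$.

\begin{proposition}\label{logder}
For every $\xi\in\cS(\R)$ the drift $b(\xi)$ belongs to $L^2(\nu)$, and
\begin{equation}\label{ibp}
\int(\nabla F,\xi)\,d\nu=-2\int F\,b(\xi)\,d\nu,\qquad F\in\Cyl .
\end{equation}
For every $\lambda$, $(b_n-\bar b_n,e_\lambda)\to0$ in $L^2(\nu)$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Let $\xi\in K_n$ and let $F$ be based on $K_n$. Integration by parts against $\psi_{K_n}^2$ gives \eqref{ibp} with $(\bar b_n,\xi)$ in place of $b(\xi)$. Hence $(\bar b_n,\xi)$ is a martingale in $n$. By Theorem \ref{area} it is bounded in $L^2(\nu)$, so it converges to some $\bar b(\xi)\in L^2(\nu)$. Put $R\xi=b(\xi)-\bar b(\xi)$. Fatou's lemma and Theorem \ref{area} give
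\[
\sum_\lambda\E|Re_\lambda|^2<\infty .
\]
So $R$ extends to a Hilbert--Schmidt operator from $L^2(\R)$ to $L^2(\mu)$, and $\bar b=b-R$ extends continuously to $\cS(\R)$.

By (B3), $\bar b$ takes its values in $L^2(\nu)$, and \eqref{ibp} holds with $\bar b$ for all $\xi\in\cS(\R)$ and $F\in\Cyl$. This formula determines $\bar b$. Since $\nu$ is translation invariant, $\bar b$ commutes with space translations, and so does $R$. Thus $R^*R$ is a compact operator on $L^2(\R)$ which commutes with translations. It is a compact Fourier multiplier, hence zero. Therefore $b=\bar b$.
\end{proof}

By \eqref{ibp} the energy form
\[
\cE(F,G)=\frac12\int(\nabla F,\nabla G)\,d\nu,\qquad F,G\in\Cyl,
\]
is the form of the symmetric operator
\begin{equation}\label{H0}
H_0F=-\frac12\sum_{j,l}(\xi_j,\xi_l)\,\partial_j\partial_lf-\sum_jb(\xi_j)\,\partial_jf .
\end{equation}
So it is closable, and its closure is a Dirichlet form.

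\begin{definition}
The \emph{Dirichlet operator} $H$ of $\nu$ is the self-adjoint operator of the closure of $\cE$, that is, the Friedrichs extension of $H_0$.
\end{definition}

\section{The Hamiltonian}

\begin{theorem}\label{main}
Let $\mu$ be a state, $\nu$ its vacuum measure, and $H$ the Dirichlet operator of $\nu$.

\noindent{\rm 1)} For all $F\in L^2(\nu)$, $t\in\R$ and $u\ge0$,
\[
\E\big[F(\phi_{t+u})\mid\cF_t\big]=(e^{-uH}F)(\phi_t).
\]
{\rm 2)} For every $\alpha>0$ the space $(\alpha+H_0)\Cyl$ is dense in $L^1(\nu)$. The operator $H$ is the only self-adjoint extension of $H_0$ whose semigroup is sub-Markovian.
\end{theorem}

\begin{proof}
Fix $\alpha>0$ and a real $F\in\Cyl$ based on some $K_{n_0}$. By (B3) such functions are dense in the form domain, with the norm given by $\cE_\alpha=\cE+\alpha(\cdot,\cdot)_{L^2(\nu)}$. Below, $\|\cdot\|$ is the norm of $L^2(\nu)$ for scalar or vector valued functions.

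For $n\ge n_0$ choose $a_n\in C_c^\infty(K_n;K_n)$ with $\|a_n-\bar b_n\|\le1/n$. Let $v_n\in C_b^\infty(K_n)$ solve the elliptic equation
\[
\alpha v_n-\tfrac12\Delta v_n-a_n\cdot\nabla v_n=F .
\]
The maximum principle gives $\sup|v_n|\le\alpha^{-1}\sup|F|$. For $G\in C_b^\infty(K_n)$, integration by parts on $K_n$ gives
\begin{equation}\label{galerkin}
\cE_\alpha(v_n,G)=\int FG\,d\nu+\int G\,(a_n-\bar b_n)\cdot\nabla v_n\,d\nu .
\end{equation}
The last term is at most $n^{-1}\sup|G|\,\|\nabla v_n\|$.

Taking $G=v_n$ shows that $v_n$ is bounded in the form norm. Taking $G$ fixed shows that $v_n$ converges weakly in the form domain to $v=(\alpha+H)^{-1}F$. Taking $G=v_n$ once more gives
\[
\cE_\alpha(v_n,v_n)\to\int Fv\,d\nu=\cE_\alpha(v,v).
\]
So $v_n\to v$ strongly in the form norm.

By \eqref{H0},
\[
(\alpha+H_0)v_n=F-r_n,\qquad r_n=(b_n-a_n)\cdot\nabla v_n .
\]
We claim that $r_n\to0$ in $L^1(\nu)$. By Theorem \ref{area}, $M=\sup_n\|b_n-a_n\|$ is finite. For $G\in\Cyl$ based on a fixed $K_l$,
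\[
\int|r_n|\,d\nu\le M\,\|\nabla v_n-\nabla G\|+\int|(b_n-a_n)\cdot\nabla G|\,d\nu .
\]
The gradient $\nabla G$ has finitely many components, all bounded. So the last integral tends to zero by Proposition \ref{logder}. Hence $\limsup\int|r_n|\,d\nu\le M\|\nabla v-\nabla G\|$, which is arbitrarily small for suitable $G$. This proves the claim, and with it the density statement in 2).

If $\tilde H$ is a sub-Markovian self-adjoint extension of $H_0$, its resolvent is bounded on $L^1(\nu)$. Therefore
\[
(\alpha+\tilde H)^{-1}F=\lim_n(\alpha+\tilde H)^{-1}(F-r_n)=\lim_nv_n=(\alpha+H)^{-1}F ,
\]
and $\tilde H=H$.

For 1) we apply It\^o's formula to $e^{-\alpha u}v_n(\phi_u)$, using \eqref{sde} with $K=K_n$. This gives
\[
v_n(\phi_0)=\int_0^\infty e^{-\alpha u}\,\E\big[(F-r_n)(\phi_u)\mid\cF_0\big]\,du .
\]
By stationarity, the contribution of $r_n$ has norm at most $\alpha^{-1}\int|r_n|\,d\nu$ in $L^1(\mu)$. In the limit
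\[
\big((\alpha+H)^{-1}F\big)(\phi_0)=\int_0^\infty e^{-\alpha u}\,\E\big[F(\phi_u)\mid\cF_0\big]\,du
\]
for all $\alpha>0$. Uniqueness of Laplace transforms and continuity in $u$ give 1) for $t=0$ and this $F$. Density and stationarity give the general case.
\end{proof}

\begin{corollary}\label{OS}
A state is determined by its vacuum measure. It is invariant under time reflection and is reflection positive. Its Osterwalder--Schrader Hilbert space is $L^2(\nu)$, and its Hamiltonian is $H$. In particular the vacuum vector is cyclic for the time zero field.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, $(\phi_t)$ is a stationary Markov process whose transition semigroup $e^{-tH}$ is symmetric and depends only on $\nu$. This proves the first assertion and the reflection invariance. Let $\Psi\in L^2(\mu)$ depend on the field at positive times, and let $\Psi^-$ be its reflection. Then
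\[
\E\big[\overline{\Psi^-}\,\Psi\big]=\E\big|\E[\Psi\mid\phi_0]\big|^2\ge0 .
\]
So $\Psi\mapsto\E[\Psi|\phi_0]$ induces a unitary map from the Osterwalder--Schrader space onto $L^2(\nu)$. By the Markov property it carries $\theta_t$ to $e^{-tH}$.
\end{proof}

\begin{corollary}\label{euclid}
For every straight line in $\R^2$, the fields in the two half planes are conditionally independent given the field on the line. Every state is invariant under the full Euclidean group.
\end{corollary}

\begin{proof}
The image of a state under a Euclidean motion is a state. So Theorem \ref{main} and Corollary \ref{OS} apply to every line. Reflections in lines generate the Euclidean group.
\end{proof}

We finally express the result in the calculus of \cite{KSWY98}. There $D(\xi)$ is the derivative in direction $\xi$, and $Q_1^\nu(\xi)=D(\xi)^*1$ is the first element of the dual Appell system.

\begin{corollary}\label{poly}
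The vacuum measure is analytic and non-degenerate in the sense of \cite{KSWY98}. The polynomials in the variables $\langle\cdot,\xi\rangle$, $\xi\in\cS(\R)$, are a form core for the Hamiltonian. On them
\[
H=\frac12\sum_\lambda D(e_\lambda)^*D(e_\lambda)
\]
in the sense of forms, and $Q_1^\nu(\xi)=2H\langle\cdot,\xi\rangle\in L^2(\nu)$.
\end{corollary}

\begin{proof}
Analyticity follows from \eqref{lap}. By \eqref{RN} for admissible shifts, $\nu$ is quasi-invariant under $\cS(\R)$, which implies non-degeneracy \cite[Section 3]{KSWY98}. Polynomials belong to the form domain, by truncation. The two formulas then follow from the definition of $\cE$ and from \eqref{ibp}.

Let $G$ in the form domain be $\cE_1$-orthogonal to all polynomials. The function
\[
z\mapsto\int\Big(G+\frac z2(\nabla G,\xi)\Big)e^{z\langle\cdot,\xi\rangle}\,d\nu
\]
is holomorphic in a strip around the imaginary axis, and all its derivatives vanish at $0$. So $G$ is $\cE_1$-orthogonal to all trigonometric polynomials. These are dense in $\Cyl$ for the form norm, and hence $G=0$.
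\end{proof}

\head{Note.} Theorem \ref{main} does not assert that $H_0$ is essentially self-adjoint in $L^2(\nu)$. That would follow from an $L^2$ bound on the error $r_n$, which the area law does not provide. Corollary \ref{euclid} concerns half planes, and we make no claim for other unbounded regions.

\end{document}
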